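\documentclass[10pt]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmaa}{Theorem A'}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{exa}{Example A}
\newtheorem*{prob}{Problem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Non-holomorphic stable minimal surfaces]{Non-holomorphic stable minimal surfaces of least genus and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 1$, we construct a complete stable branched minimal surface in $\R^5$, of genus $g$ and finite total curvature, that is not holomorphic for any orthogonal complex structure. In $\R^7$ we construct properly embedded ones. The case $g=1$ settles a question left open by Fraser and Schoen. We also show that whenever $g\geq 4$ and $5\leq n\leq 2g$, some flat $n$-torus contains a full, immersed, stable and non-holomorphic minimal surface of genus $g$. By theorems of Micallef, neither the genus bounds nor the dimension $5$ can be lowered. The proofs use the surplus in the new main inequality for two opposite Hopf differentials to stabilize an unstable surface.
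\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stable minimal surfaces}
In this paper, a \emph{minimal map} is a non-constant, harmonic and weakly conformal map from a connected Riemann surface to $\R^n$ or to a flat torus. It may have branch points. It is \emph{stable} if no compactly supported variation lowers its area to second order. We call it \emph{holomorphic} if it lies in a translate of an even dimensional subspace (or subtorus) and is holomorphic for a constant orthogonal complex structure there. A complete minimal map $X$ to $\R^n$ has \emph{genus $g$ and finite total curvature} if its domain is a finitely punctured closed Riemann surface of genus $g$ and $\partial X$ is meromorphic at the punctures. For immersions, this agrees with the usual meaning \cite{CO}.

Holomorphic maps minimize area, so they are stable. The Bernstein problem in higher codimension asks when the converse holds. The basic positive results are those of Micallef \cite{Mi1}, \cite{Mi2} (see also \cite{ST} for branched surfaces of genus $0$).

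\begin{thm}[Micallef]\label{micallef}
A complete stable minimal map to $\R^n$ of genus $g$ and finite total curvature is holomorphic if $n\leq 4$ or $g=0$. A stable minimal map from a closed Riemann surface to a flat $4$-torus is holomorphic.
\end{thm}

Arezzo, Micallef and Pirola \cite{AMP} showed that some restriction is needed, by finding non-holomorphic stable surfaces of genus $2$ in a Euclidean space of dimension above twenty. This left open genus $1$, as well as the low dimensions. Fraser and Schoen raise the genus $1$ question in the introduction of \cite{FS}, and prove holomorphicity under the stronger hypothesis that all finite covers are stable. Sagman and Thalmaier \cite{ST} extended their theorem, and remarked that they knew of no surface of this type that is stable without being covering stable. Li and Wang \cite{LW} have since shown that covering stability implies holomorphicity in every genus. For other recent positive results, see \cite{CKM} and \cite{EFM}.

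We prove that, for stability alone, Micallef's two cases are the only ones.

\begin{thma}
For every $g\geq 1$, there is a once-punctured closed Riemann surface $\Sigma$ of genus $g$ that admits
\begin{enumerate}
\item a proper minimal map $\Sigma\to\R^5$, and
\item a proper conformal minimal embedding $\Sigma\to\R^7$,
\end{enumerate}
both of which are complete, stable, of finite total curvature, and not holomorphic.
\end{thma}

The maps in (1) are allowed branch points, as are those in \cite{FS}, \cite{ST} and \cite{LW}. They are stable under all compactly supported variations, including those that move the branch points. If we permit two ends, a genus $1$ example fits on one line.

\begin{exa}
On the twice-punctured square torus $\{(u,w)\in\C^2: w^2=u^4-1\}$, the formula
$$X(u,w)=\Big(u^4-\tfrac16\overline{u}^6,\ \tfrac45\re u^5,\ \tfrac83(w^3-iu^6)\Big)\in\C\times\R\times\C$$
defines a proper, stable and non-holomorphic minimal map to $\R^5$ of finite total curvature. The map $(X,u+w)$ to $\R^7$ has the same properties and is an immersion.
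\end{exa}

In higher dimension, we can also prescribe the conformal structure.

\begin{thmaa}
Let $M$ be any closed Riemann surface of genus $g\geq 1$ and let $p_0\in M$. Then $M\setminus\{p_0\}$ has a proper, stable and non-holomorphic conformal minimal embedding in $\R^{6g+7}$ with finite total curvature.
\end{thmaa}

There is a parallel problem for closed surfaces in flat tori. A map to a torus is \emph{full} if it does not lie in a translate of a proper subtorus. A full minimal surface of genus $g$ in an $n$-torus has $n\leq 2g$. If it is stable and $g\leq 3$, then it is holomorphic: the hyperelliptic case is another result of Micallef (see \cite{AM}), and a non-hyperelliptic canonical curve of genus $3$ lies on no quadric. Arezzo and Micallef \cite{AM} found non-holomorphic stable surfaces by deforming holomorphic curves, for instance a non-hyperelliptic curve of genus $g\geq 4$ inside its Jacobian. We know of no earlier example in a torus of dimension $5$ or $6$. The next theorem realizes every pair $(g,n)$ that the results above do not exclude.

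\begin{thmb}
Let $g\geq 4$ and $5\leq n\leq 2g$. There is a full conformal minimal immersion of a closed Riemann surface of genus $g$ into a flat $n$-torus that is stable and not holomorphic.
\end{thmb}

\subsection{The new main inequality to second order}
Our starting point is Sagman's proof that minimal diffeomorphisms are stable \cite{Sa}. He varies the factors of a map to a product independently, and uses the Reich-Strebel formula to bound the change in energy in terms of their Hopf differentials. The non-negativity of this bound is the new main inequality of Markovi\'c. For two opposite differentials $\phi$ and $-\phi$ it always holds. The reason given in \cite{Sa} is that they define a conformal map to a $2$-dimensional space, where energy dominates area and area is controlled by topology. For three or more differentials the inequality can fail \cite{M}, \cite{MSS}.

We use the surplus in the inequality for an opposite pair to pay for its failure for a triple. In Example A, the first three coordinates form an unstable surface in $\R^3$, and the last two are the opposite pair. Our differentials are squares, so the plane plays the role of the product of trees in \cite{Sa}. To compare the surplus with the deficit, we compute both exactly to second order.

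Let $M$ be a closed Riemann surface of genus $g$, with canonical bundle $K$, and let $L$ be a holomorphic line bundle on $M$. A dot denotes the complex bilinear extension of the Euclidean inner product. A \emph{null tuple} is an element $\Phi\in H^0(L)^n$ that vanishes nowhere and satisfies $\Phi\cdot\Phi=0$. It is \emph{isotropic} if $\Phi(p)\cdot\Phi(q)=0$ for all $p,q\in M$.

Fix a marking of $M$. Let $\omega_1,\dots,\omega_g$ be the normalized abelian differentials, $(Y^{jk})$ the inverse of the imaginary part of the period matrix, and $\Omega$ the fundamental bidifferential (see Section \ref{periods}). In a local trivialization, $\Phi(p)\cdot\Phi(q)=-\frac12(\Phi(p)-\Phi(q))\cdot(\Phi(p)-\Phi(q))$. This double zero on the diagonal cancels the pole of $\Omega$, and hence
$$S_\Phi(p,q)=\Omega(p,q)\,\Phi(p)\cdot\Phi(q)$$
is an element of $H^0(K\otimes L)\otimes H^0(K\otimes L)$. For $\xi\in H^0(K\otimes L)^*$, set
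\begin{equation}\label{I}
I_\Phi(\xi)=2\sum_{j,k=1}^g Y^{jk}\,\im\xi(\omega_j\Phi)\cdot\im\xi(\omega_k\Phi)+\frac1\pi\re\,(\xi\otimes\xi)(S_\Phi),
\end{equation}
where $\xi$ is applied to $\omega_j\Phi$ componentwise.

\begin{defn}
A null tuple $\Phi$ is \emph{positive} if $I_\Phi(\xi)>0$ for all $\xi\neq 0$.
\end{defn}

We will see that positivity is independent of the marking, and that it implies the stability of every minimal map with Gauss map $[\Phi]$. Theorems A and B are consequences of the following.

\begin{thmc}
For every $g\geq 1$, some closed Riemann surface of genus $g$ carries a positive null $5$-tuple that is not isotropic. For every $g\geq 4$, there is one with $L=K$.
\end{thmc}

\begin{remark}
The form (\ref{I}) has several precedents. The new main inequality was expanded to second order in \cite{M}, \cite{MS} and \cite{MSS}, and the expansion is used to destabilize surfaces of genus $0$ in \cite{ST}. For surfaces in flat tori, Ejiri reduced the index to a finite dimensional problem about periods (see \cite{ES}). Multiplying a quadric by a bidifferential is how Colombo, Frediani and Ghigi \cite{CFG} describe the second fundamental form of the Torelli map. We derive the formula we need from scratch.
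\end{remark}

\subsection{Outline of the argument}

\subsubsection{Theorem C}
On the square torus, an addition formula for the Weierstrass function turns (\ref{I}) into an explicit form in four complex variables, and we check by hand that one well chosen opposite pair makes it positive. To raise the genus, we join copies of this torus and lines in the null quadric into a nodal curve, and then smooth the nodes. If $t$ is the smoothing parameter, the new variations gain an amount of order $1/\log(1/|t|)$ from the first term of (\ref{I}), and lose only $O(|t|)$ from the second.

\subsubsection{Theorems A and B}
Stability depends only on the Gauss map, so we may multiply the Weierstrass data by a scalar function. This freedom is also exploited in \cite{ST}. It makes the period problem in $\R^5$ linear, at the cost of branch points. A second opposite pair removes the branch points and the self-intersections, and cannot destroy stability. When $L=K$, the form $I_\Phi$ is a multiple of the Hessian of the energy on Teichm\"uller space. Since it is non-degenerate, we can perturb the periods until they generate a lattice.

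\subsection{Future perspectives}
Theorems A and B settle the problem for branched surfaces of finite total curvature and for immersed surfaces in tori. For immersed surfaces of finite total curvature, two dimensions remain, and we do not decide them.

\begin{prob}
Is there a complete, oriented, stable and non-holomorphic minimal immersion of finite total curvature in $\R^5$ or in $\R^6$?
\end{prob}

One would have to solve the period problem inside the set of positive null tuples without introducing zeros. In another direction, each of our examples has an unstable finite cover by \cite{LW}. It would be interesting to know how large the least degree of such a cover can be when $g$ and $n$ are fixed.

\section{Minimal maps}
We write tensors on a Riemann surface through their coefficients in a local coordinate $z$, and $dA$ is the Euclidean area element of that coordinate. All of our integrands are independent of the coordinate.

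\subsection{Energy and area}
A smooth map $X$ to $\R^n$ or a flat torus has energy density $e=2|X_z|^2$, Hopf differential $\phi=X_z\cdot X_z$, and area density $a=\sqrt{e^2-4|\phi|^2}$. For a minimal map $X$ and a smooth compactly supported $\R^n$-valued function $V$, put
\begin{equation}\label{Q}
Q_X(V)=\int\Big(|V_z|^2-2\frac{|V_z\cdot X_z|^2}{|X_z|^2}\Big)dA.
\end{equation}

\begin{lem}
On any relatively compact domain containing the support of $V$, the area of $X+tV$ exceeds that of $X$ by $2t^2Q_X(V)+o(t^2)$.
\end{lem}

\begin{proof}
Let $e_t,\phi_t,a_t$ be the quantities above for $X+tV$. Since $X$ is harmonic, $\int(e_t-e_0)dA=2t^2\int|V_z|^2dA$. Away from the branch points, $\phi_t=2tV_z\cdot X_z+O(t^2)$, and so
$$\frac{e_t-a_t}{t^2}=\frac{4|\phi_t|^2}{t^2(e_t+a_t)}\longrightarrow 4\frac{|V_z\cdot X_z|^2}{|X_z|^2}.$$
If $\lambda_1,\lambda_2$ are the singular values of $dX+t\,dV$, then $e_t-a_t=\frac12(\lambda_1-\lambda_2)^2$. They agree at $t=0$, so $e_t-a_t\leq 2t^2|dV|^2$ everywhere. The lemma follows by dominated convergence.
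\end{proof}

Thus $X$ is stable precisely when $Q_X\geq 0$. For normal $V$, the number $4Q_X(V)$ is the usual index form $\int|(dV)^\perp|^2-|(dV)^\top|^2$. It is clear from (\ref{Q}) that stability survives the inclusion $\R^n\subset\R^{n+1}$.

Let $\Phi$ be a null tuple on $M$. A minimal map $X$ defined on a domain in $M$ \emph{has Gauss map} $[\Phi]$ if $\partial X=\eta\Phi$ for a holomorphic section $\eta$ of $K\otimes L^{-1}$ over that domain. In this case we may replace $X_z$ by $\Phi$ in (\ref{Q}). If $X$ is holomorphic, then $X_z$ takes values in an eigenspace of an orthogonal complex structure, and the dot product vanishes on such an eigenspace. Therefore, \emph{if $\Phi$ is not isotropic, then $X$ is not holomorphic}.

We will often use that a null vector $v\in\C^n$ satisfies $|\re v|=|\im v|=|v|/\sqrt2$. In particular, it is zero if its real or its imaginary part is zero.

\subsection{Periods and the fundamental bidifferential}\label{periods}
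The following facts are classical \cite{Fay}. A marking is a symplectic basis $A_j,B_j$ of $H_1(M,\Z)$. The abelian differentials are normalized by $\int_{A_j}\omega_k=\delta_{jk}$, and the matrix
$$Y_{jk}=\im\int_{B_j}\omega_k=\int_M\omega_j\overline{\omega_k}\,dA$$
is real, symmetric and positive definite. The fundamental bidifferential $\Omega$ is the symmetric meromorphic section of $K\boxtimes K$ on $M\times M$ that is holomorphic off the diagonal, differs from $(z-z')^{-2}dz\,dz'$ by a holomorphic term near the diagonal, and satisfies
\begin{equation}\label{Omega}
\int_{A_j}\Omega(\cdot,q)=0,\qquad \int_{B_j}\Omega(\cdot,q)=2\pi i\,\omega_j(q).
\end{equation}
The $\omega_j$, $Y$ and $\Omega$ depend only on the $A$-cycles.

On the square torus $\C/\lambda(\Z+i\Z)$, we have $\omega_1=dz/\lambda$ and $Y=1$. The Legendre relation and the symmetry $\wp(iz)=-\wp(z)$ give
\begin{equation}\label{square}
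\Omega=\wp(z-z')\,dz\,dz'+\pi\,\omega_1\otimes\omega_1.
\end{equation}

\subsection{Nodal curves}\label{nodal}
Let $C_0$ be a connected compact nodal curve of arithmetic genus $g$, with smooth components $C_v$. Its dual graph has a vertex for each component and an edge for each node, and we orient the edges. We write $K$ for the dualizing sheaf. Its sections are $1$-forms on the components that have at most simple poles at the nodes, with opposite residues on the two branches. We let $\Res_e$ be the residue at the node $e$ on its initial branch. By the residue theorem, the residues of a section of $K$ form a cycle on the dual graph.

A \emph{smoothing} of $C_0$ is a proper flat holomorphic family of curves $C_t$ over a small disk, with $C_t$ smooth for $t\neq 0$, that has the form $\zeta\zeta'=t$ near each node. Smoothings exist, by plumbing. We use Grauert's theorem \cite[Theorem I.8.5]{BHPV} in the following form. If a line bundle on a proper flat family over a complex manifold has fibrewise $h^0$ constant, then the spaces of fibrewise sections form a holomorphic vector bundle, whose local sections are the sections of the line bundle on the total space.

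Let $g'$ be the sum of the genera of the components. We take $A_1,\dots,A_{g'}$ to be $A$-cycles of the components, chosen disjoint and away from the nodes. We fix a spanning tree of the dual graph, and take $A_{g'+1},\dots,A_g$ to be small loops around the nodes outside the tree. These curves persist on $C_t$, where they are the $A$-cycles of a marking.

A section of $K$ on $C_0$ with no $A$-periods has no residues, since a tree supports no cycle. It is then holomorphic on every component, and hence zero. It follows that the normalized differentials $\omega_j(t)$ extend holomorphically to $t=0$. For $j\leq g'$, the form $\omega_j(0)$ is a normalized differential of one component, extended by zero. For $j>g'$, the cycles $(2\pi i\Res_e\omega_j(0))_e$ form an integral basis for the cycles of the graph.

\section{Proofs}

\subsection{The Reich-Strebel formula}
Suppose a map has energy density $e$ and Hopf differential $\phi$, and we deform the conformal structure of its domain by a Beltrami form $\mu$. The formula of Reich and Strebel \cite{RS} says that the energy changes by
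\begin{equation}\label{RS}
\int\frac{2e|\mu|^2-4\re(\mu\phi)}{1-|\mu|^2}\,dA.
\end{equation}
For the map $X+tV$ with $X$ minimal, and the Beltrami form $t\mu$, the coefficient of $t^2$ in the energy is therefore $2\mathcal{R}(\mu X_z,V)$, where
$$\mathcal{R}(\beta,V)=\int\big(|V_z|^2-4\re(\beta\cdot V_z)+2|\beta|^2\big)dA$$
for a $\C^n$-valued $(0,1)$-form $\beta$. Unlike $Q_X$, this is a sum over the coordinates of $\R^n$, and so it can be minimized one coordinate at a time.

\begin{prop}\label{formula}
Let $\Phi$ be a null tuple on $M$ and $\mu$ a smooth $L^{-1}$-valued $(0,1)$-form. Define $\xi\in H^0(K\otimes L)^*$ by $\xi(s)=\int_M\mu s\,dA$. Then
$$\min_{V\in C^\infty(M,\R^n)}\mathcal{R}(\mu\Phi,V)=2I_\Phi(\xi).$$
\end{prop}

\begin{proof}
We first take $\beta$ and $V$ to be scalar. By Hodge theory, $\beta=\overline\partial h+\overline\theta$, where $\theta$ is a holomorphic $1$-form and $h=h_1+ih_2$ is a smooth function with $h_1,h_2$ real. By Stokes' theorem, $\int\overline\theta F_z\,dA=0$ for every function $F$, and $\int F_{\overline z}G_z\,dA$ is real when $F$ and $G$ are real. With $L^2$ norms, this gives
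$$\mathcal{R}(\beta,V)=\|(V-2h_1)_z\|^2-2\|(h_1)_z\|^2+2\|(h_2)_z\|^2+2\|\theta\|^2.$$
Since $\re\int h_z\beta\,dA=\re\int h_zh_{\overline z}\,dA=\|(h_1)_z\|^2-\|(h_2)_z\|^2$, we get
\begin{equation}\label{min}
\frac12\min_V\mathcal{R}(\beta,V)=\|\theta\|^2-\re\int h_z\beta\,dA.
\end{equation}

To find $\theta$ and $h_z$, put $m_j=\int\beta\omega_j\,dA$ and define a $(1,0)$-form by
$$\mathcal{B}\beta(p)=-\frac1\pi\,\mathrm{p.v.}\!\int_M\Omega(p,q)\beta(q)\,dA(q).$$
We claim that $\beta+\mathcal{B}\beta$ is smooth and closed, with $A$-periods $0$ and $B$-periods $-2im_j$. By a partition of unity, we may assume that $\beta$ is supported in a coordinate disk. In that disk, $\mathcal{B}\beta$ is the Beurling transform of $\beta$ plus a holomorphic form, and off the support of $\beta$ it is holomorphic. So $\beta+\mathcal{B}\beta$ is smooth and closed. Its periods are given by (\ref{Omega}), using cycles that avoid the disk.

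With $c=Y^{-1}m$, the harmonic form $\sum_jc_j(\overline{\omega_j}-\omega_j)$ has the same periods, so it differs from $\beta+\mathcal{B}\beta$ by an exact form. Separating types,
$$\overline\theta=\sum_jc_j\overline{\omega_j},\qquad \partial h=\mathcal{B}\beta+\sum_jc_j\omega_j.$$
The right hand side of (\ref{min}) is thus
$$\overline m^TY^{-1}m-\re(m^TY^{-1}m)-\re\int\beta\,\mathcal{B}\beta\,dA=2(\im m)^TY^{-1}(\im m)-\re\int\beta\,\mathcal{B}\beta\,dA.$$
Now take $\beta=\mu\Phi_a$, so that $m_j=\xi(\omega_j\Phi_a)$, and sum over $a=1,\dots,n$. The singular kernels $\Omega(p,q)\Phi_a(p)\Phi_a(q)$ add up to $S_\Phi$, and we obtain (\ref{I}).
\end{proof}

Every $\xi$ comes from some $\mu$, so $I_\Phi$ does not depend on the marking. It is also unchanged when an element of $O(n)$ is applied to $\Phi$.

\begin{cor}\label{stable}
If $\Phi$ is positive, then every minimal map with Gauss map $[\Phi]$ is stable.
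\end{cor}

\begin{proof}
Let $X$ be such a map. Extend a compactly supported $V$ by zero to $M$, and take $\mu=\overline{V_z\cdot\Phi}/|\Phi|^2$. Then $Q_X(V)=\mathcal{R}(\mu\Phi,V)\geq 2I_\Phi(\xi)\geq 0$.
\end{proof}

\subsection{Opposite pairs}
If $f$ is a holomorphic function, then $\re f$ and $\im f$ have opposite Hopf differentials. The first part of the next lemma says that adding such a pair does no harm, and the second part measures the gain.

\begin{lem}\label{pair}
\begin{enumerate}
\item If $X:\Sigma\to\R^n$ is a stable minimal map and $f:\Sigma\to\C$ is holomorphic and non-constant, then $(X,f):\Sigma\to\R^{n+2}$ is a stable minimal map.
\item If $\Phi$ is a null tuple and $\psi\in H^0(L)$, then $\Phi'=(\Phi,\psi,-i\psi)$ is a null tuple, and
$$I_{\Phi'}(\xi)=I_\Phi(\xi)+2\sum_{j,k}Y^{jk}\xi(\omega_j\psi)\overline{\xi(\omega_k\psi)}.$$
\end{enumerate}
In both cases, the new coordinates leave the product $X_z(p)\cdot X_z(q)$, respectively $\Phi(p)\cdot\Phi(q)$, unchanged.
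\end{lem}

\begin{proof}
The last assertion holds because $(1,-i)$ is null. It shows that $(X,f)$ is minimal and that $S_{\Phi'}=S_\Phi$, and (2) now follows from (\ref{I}).

For (1), we apply the inequality $|b+b'|^2/(c+c')\leq|b|^2/c+|b'|^2/c'$, valid for $c,c'>0$, to the second term in (\ref{Q}). It gives
$$Q_{(X,f)}(V,V')\geq Q_X(V)+Q_f(V').$$
As $f$ maps to a plane, the integrand of $Q_f(V')$ is $\frac12\det dV'$. This integrates to zero.
\end{proof}

\subsection{The square torus}\label{torus}
Let $E$ be the closed Riemann surface of $w^2=u^4-1$, with its nowhere vanishing differential $dz=du/w$. The automorphism $(u,w)\mapsto(iu,w)$ multiplies $dz$ by $i$, so $E=\C/\lambda(\Z+i\Z)$ for some $\lambda$. By the Schwarz-Christoffel formula and the symmetry $u\mapsto 1/u$, each of the four components of $\{|u|\neq 1\}$ is a flat square with half-diagonal $\int_0^1(1-s^4)^{-1/2}ds<\pi/2$. Adding up their areas,
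\begin{equation}\label{area}
|\lambda|^2<2\pi^2<7\pi.
\end{equation}

\begin{lem}\label{addition}
For points $p=(u,w)$ and $q=(u',w')$ of $E$, with flat coordinates $z$ and $z'$,
$$2(u-u')^2\wp(z-z')=u^2u'^2-1+ww'.$$
\end{lem}

\begin{proof}
This is a classical addition formula, and we recall the proof. Since $(u^2u'^2-1)^2-(ww')^2=(u^2-u'^2)^2$, we can define
$$G(p,q)=\frac{u^2u'^2-1+ww'}{2(u-u')^2}=\frac{(u+u')^2}{2(u^2u'^2-1-ww')}.$$
Fix $q$ with $w'\neq 0,\infty$. The first expression is finite when $u\neq u'$, including at $u=\infty$, and the second is finite at $p=(u',-w')$. The only pole is therefore at $p=q$, where the leading term is $(z-z')^{-2}$. Hence $G-\wp(z-z')$ is independent of $p$, and by symmetry it is constant. Applying $(u,w)\mapsto(iu,w)$ to both points changes its sign, so it is zero.
\end{proof}

Let $L$ be the line bundle of the polar divisor of $u^2$. It has degree $4$, so it is very ample, and $1,u,u^2,w$ is a basis of $H^0(L)$. Put $\psi=w-iu^2$ and
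\begin{equation}\label{Phi}
\Phi_E=\big(4-u^2,\ -i(4+u^2),\ 4u,\ 16\psi,\ -16i\psi\big).
\end{equation}
The components span $H^0(L)$, so $\Phi_E$ vanishes nowhere and $[\Phi_E]$ is an embedding. We have
\begin{equation}\label{product}
\Phi_E(p)\cdot\Phi_E(q)=-8(u-u')^2,
\end{equation}
so $\Phi_E$ is a null tuple and is not isotropic.

\begin{prop}\label{base}
$\Phi_E$ is positive.
\end{prop}

\begin{proof}
Insert (\ref{square}) in (\ref{I}), and use that $2|\im m|^2+\re(m\cdot m)=|m|^2$ for $m\in\C^5$. By (\ref{product}) and Lemma \ref{addition},
$$\pi I_{\Phi_E}(\xi)=\frac{\pi}{|\lambda|^2}|\xi(\Phi_E\,dz)|^2-4\re\big(\xi(u^2dz)^2-\xi(dz)^2+\xi(w\,dz)^2\big).$$
The numbers $\xi_j=\xi(u^jdz)$, $j=0,1,2$, and $\xi_3=\xi(\psi\,dz)$ are coordinates for $\xi$. We have
$$|\xi(\Phi_E\,dz)|^2=32|\xi_0|^2+16|\xi_1|^2+2|\xi_2|^2+512|\xi_3|^2.$$
Since $\xi(w\,dz)=\xi_3+i\xi_2$, the expression under the real part is $\xi_3^2+2i\xi_2\xi_3-\xi_0^2$. The term $\xi_2^2$ has cancelled, which is the reason for our choice of $\psi$. Using (\ref{area}),
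\begin{align*}
7\pi I_{\Phi_E}(\xi)&\geq 4|\xi_0|^2+16|\xi_1|^2+2|\xi_2|^2+484|\xi_3|^2-56|\xi_2||\xi_3|\\
&=4|\xi_0|^2+16|\xi_1|^2+2(|\xi_2|-14|\xi_3|)^2+92|\xi_3|^2,
\end{align*}
which is positive unless $\xi=0$.
\end{proof}

\begin{proof}[Proof of Example A]
Since $d(w^3)=6u^3w\,du$, we find that $2\partial X=u^3\Phi_E\,du$. So $X$ is a minimal map with Gauss map $[\Phi_E]$. It is stable by Corollary \ref{stable} and Proposition \ref{base}, and it is not holomorphic by (\ref{product}). Its first complex coordinate is already proper. The branch points of $X$ are the points where $u=0$ or $w=0$, and $d(u+w)=(w+2u^3)dz$ is non-zero at all of them. Lemma \ref{pair} gives the statement about $(X,u+w)$.
\end{proof}

\subsection{Smoothing nodes}
We resume the notation of Section \ref{nodal}. Let $L$ be a line bundle on $C_0$ that has positive degree on every component, and let $\Phi\in H^0(C_0,L)^n$ be nowhere zero with $\Phi\cdot\Phi=0$. Each node $e$ determines a real $2$-plane $P_e=\re(\C\Phi(e))\subset\R^n$.

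\begin{defn}
The pair $(C_0,\Phi)$ is \emph{admissible} if
\begin{enumerate}
\item the restriction $\Phi_v$ of $\Phi$ to each component $C_v$ is positive, and
\item whenever vectors $a_v\in\R^n$ satisfy $a_v-a_{v'}\in P_e$ for every node $e$ joining $C_v$ to $C_{v'}$, all of the $a_v$ are equal.
\end{enumerate}
\end{defn}

\begin{remark}\label{check}
On a rational component where $L$ has degree $1$, we have $H^0(K_{C_v}\otimes L)=0$, and (1) is vacuous.

To check (2), say that two components are \emph{doubly linked} if they meet at two nodes $e,e'$ for which $\Phi(e)$ and $\Phi(e')$ are linearly independent and $\Phi(e)\cdot\Phi(e')=0$. Every non-trivial combination of these two vectors is then a non-zero null vector, so it has non-zero real part. Hence $P_e\cap P_{e'}=0$. It follows that (2) holds if any two components are connected by a chain of double links.
\end{remark}

Put $H=H^0(C_0,K\otimes L)$. The sections with no residues form the subspace
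$$H'=\bigoplus_vH^0(C_v,K_{C_v}\otimes L).$$

\begin{lem}\label{rigid}
Let $(C_0,\Phi)$ be admissible. If $\xi\in H^*$ vanishes on $H'$, and $\im\xi(\omega_j(0)\Phi)=0$ for all $j>g'$, then $\xi=0$.
\end{lem}

\begin{proof}
We can write $\xi(s)=2\pi i\sum_e\ell_e(\Res_es)$ for some $\ell_e\in L_e^*$. The vector $v_e=\ell_e(\Phi(e))\in\C^n$ is null, $\im v_e$ lies in $P_e$, and
$$\im\xi(\omega_j(0)\Phi)=\sum_e\big(2\pi i\Res_e\omega_j(0)\big)\im v_e.$$
So the cochain $e\mapsto\im v_e$ vanishes on every cycle of the dual graph, and is the coboundary of some $(a_v)$. By admissibility, $\im v_e=0$ for all $e$. Hence every $v_e$ is zero, and so is every $\ell_e$.
\end{proof}

\begin{prop}\label{gluing}
Let $(C_0,\Phi)$ be admissible. Suppose that $L$ and $\Phi$ extend holomorphically over a smoothing $C_t$, with $\Phi\cdot\Phi=0$. Then the restriction $\Phi_t$ to $C_t$ is a positive null tuple for all small $t\neq0$.
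\end{prop}

By duality, $H^1(C_t,K\otimes L)=0$ for all small $t$, including $0$. So the spaces $H^0(C_t,K\otimes L)$ form a holomorphic vector bundle, and we identify all of them with $H$ by a holomorphic trivialization. We first need the behaviour of $S_{\Phi_t}$. The degeneration of $\Omega$ is classical \cite[Chapter III]{Fay}, but the little we use is quickly proved.

\begin{lem}\label{kernel}
In $H\otimes H$, we have $S_{\Phi_t}=\sum_vS_{\Phi_v}+O(|t|)$.
\end{lem}

\begin{proof}
Let $q\in C_t$ vary in the total space near a smooth point of $C_0$. Choose a fibre coordinate there, and move the $A$-cycles away from that point. For all such $q$, including those with $t=0$, the space $H^0(C_t,K(2q))$ has dimension $g+1$. The $A$-periods and the coefficient of the double pole map it to $\C^{g+1}$. This map is injective, because the residue theorem forbids a lone simple pole. So it is an isomorphism, and the element with coefficient $1$ and no $A$-periods depends holomorphically on $q$. For $t\neq 0$, this element is $\Omega_{C_t}(\cdot,q)$. For $q\in C_v$, it is $\Omega_{C_v}(\cdot,q)$ extended by zero.

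Choose $\dim H$ smooth points $p_k$ of $C_0$ at which evaluation gives coordinates on $H$. Choose a second such collection $q_l$, disjoint from the first, and extend all of these points to holomorphic sections of the family. The numbers $S_{\Phi_t}(p_k(t),q_l(t))$ are the coefficients of $S_{\Phi_t}$ in a holomorphic frame. By the previous paragraph they extend holomorphically to $t=0$, where they are the coefficients of $\sum_vS_{\Phi_v}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gluing}]
By compactness, $\Phi_t$ has no zeros for small $t$. Put $T=\log(1/|t|)$. Below, $c$, $C$ and $\delta$ are positive constants that do not depend on $t$.

Split the matrix $Y$ of $C_t$ into blocks $Y_{11},Y_{12},Y_{21},Y_{22}$, according to whether an index is at most $g'$ or not. Near a node, $\omega_j(t)=k_j(\zeta,\zeta')d\zeta/\zeta$ with $k_j$ holomorphic, and $k_j(0,0)=0$ if $j\leq g'$. On the neck $\{\zeta\zeta'=t,\ |\zeta|,|\zeta'|\leq r\}$, the integral of $|\zeta|^{-2}dA$ is $O(T)$, and that of $(|\zeta|+|\zeta'|)|\zeta|^{-2}dA$ is $O(r)$, uniformly in $t$. Since $Y$ is the Gram matrix of the $\omega_j(t)$, we conclude that
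$$Y_{11}\to Y_0,\qquad Y_{12}=O(1),\qquad Y_{22}=O(T),$$
where $Y_0$ is the direct sum of the corresponding matrices of the components.

For all $x,y\in\R^g$, we have $x^TY^{-1}x\geq 2x\cdot y-y^TYy$. Write $x=(x',x'')$ and take $y=(Y_{11}^{-1}x',\delta x''/T)$. For a small fixed $\delta$, this gives
\begin{equation}\label{block}
\begin{aligned}
x^TY^{-1}x&\geq x'^TY_{11}^{-1}x'+\frac\delta T\big(2|x''|^2-C|x'||x''|-C\delta|x''|^2\big)\\
&\geq x'^TY_0^{-1}x'-o(1)|x'|^2+\frac\delta T|x''|^2.
\end{aligned}
\end{equation}

Fix a norm on $H$ and let $\xi\in H^*$. Let $\xi'=(\xi_v)$ be the restriction of $\xi$ to $H'$, and set $x_j=\im\xi(\omega_j(0)\Phi)\in\R^n$. Then
$$\im\xi(\omega_j(t)\Phi_t)=x_j+O(|t||\xi|).$$
For $j\leq g'$, the vector $x_j$ depends only on $\xi'$, and $|x_j|\leq C|\xi'|$. Apply (\ref{block}) to each of the $n$ coordinates in the first term of (\ref{I}), and Lemma \ref{kernel} to the second term. We obtain
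$$I_{\Phi_t}(\xi)\geq\sum_vI_{\Phi_v}(\xi_v)-o(1)|\xi'|^2+\frac{2\delta}{T}\sum_{j>g'}|x_j|^2-C|t||\xi|^2.$$
The first sum is at least $c|\xi'|^2$, since each $\Phi_v$ is positive. By Lemma \ref{rigid}, the form $|\xi'|^2+\sum_{j>g'}|x_j|^2$ is positive definite on $H^*$. So, after decreasing $c$, for all small $t\neq 0$ and all $\xi\neq0$,
$$I_{\Phi_t}(\xi)\geq\Big(\frac{c}{\log(1/|t|)}-C|t|\Big)|\xi|^2>0.\qedhere$$
\end{proof}

\subsection{Proof of the inequality}
Theorem C is the combination of the next two propositions. The \emph{span} of a null tuple is the subspace of $\C^n$ spanned by its values. We call a subspace \emph{real} if it is invariant under conjugation.

\begin{prop}\label{allgenera}
For every $g\geq1$, some closed Riemann surface of genus $g$ carries a positive and non-isotropic null $5$-tuple $\Phi$ such that $[\Phi]$ is injective and the span of $\Phi$ is not real.
\end{prop}

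\begin{proof}
We first move $E$ onto a smooth quadric surface. Write $\Phi_E=Bx$, where $x=(x_0,\dots,x_3)=(1,u,u^2,w)$ and $B:\C^4\to\C^5$ is linear and injective. The image of $B$ is the hyperplane $\{z_5=-iz_4\}$, which is not real. The quadratic forms
$$b_s=16(x_1^2-x_0x_2)+s(x_3^2-x_2^2+x_0^2)$$
all vanish on $E$. They are non-degenerate for small $s\neq0$, and $b_0$ has matrix $B^TB$.

Since $B$ is injective, the map $B\mapsto B^TB$ to symmetric matrices is a submersion at $B$. So there are matrices $B_s\to B$ such that $B_s^TB_s$ is the matrix of $b_s$. The form (\ref{I}) of the null tuple $B_sx$ is continuous in $s$. By Proposition \ref{base}, we can fix $s\neq0$ for which $B_sx$ is positive and $W=B_s(\C^4)$ is a non-real hyperplane. The null lines in $W$ form a smooth quadric $\mathcal{Q}\cong\mathbb{P}^1\times\mathbb{P}^1$. It contains $E$ as a smooth curve of genus $1$, which must have bidegree $(2,2)$. Let $\Phi\in H^0(\mathcal{Q},\mathcal{O}(1))^5$ be given by the coordinates of $\C^5$.

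For $g=1$, we take the curve $E$. For $g\geq 2$, let $C_0$ be the union of $E$ with $g-1$ general lines of one ruling. Each line meets $E$ transversely in two points and is doubly linked to it, so $(C_0,\Phi)$ is admissible by Remark \ref{check}. Let $F_0$ be an equation of $C_0$, and let $F_1$ be a polynomial of the same bidegree $(2,g+1)$ that is non-zero at the nodes. The curves $\{F_0=tF_1\}\subset\mathcal{Q}$ form a smoothing, and have genus $g$. By Proposition \ref{gluing}, $\Phi$ is positive on them for small $t\neq 0$.

In every case, $[\Phi]$ is the inclusion of a curve that lies in no plane of $\mathbb{P}(W)$. So the span is $W$, which is not real and on which the dot product is non-degenerate.
\end{proof}

\begin{prop}\label{canonical}
For every $g\geq4$, some closed Riemann surface of genus $g$ carries a positive and non-isotropic null tuple in $H^0(K)^5$.
\end{prop}

\begin{proof}
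\emph{The blocks.} On $E$, consider the $\C^5$-valued form $\alpha=\Phi_E\,dz/(u^2-12)$. It has simple poles at the four points
$$p_\pm=(\sqrt{12},\pm\sqrt{143}),\qquad q_\pm=(-\sqrt{12},\pm\sqrt{143}).$$
Multiplication by $dz/(u^2-12)$ identifies the bundle $L$ of Section \ref{torus} with $K(p_++p_-+q_++q_-)$. So $\alpha$ is a positive null tuple for the latter bundle.

Let $r_\pm=\pm\Phi_E(p_\pm)/(2\sqrt{12}\sqrt{143})$ be the residues of $\alpha$ at $p_\pm$. They are linearly independent because $[\Phi_E]$ is injective, and $r_+\cdot r_-=0$ by (\ref{product}). Let $R\in O(5)$ be the reflection that changes the sign of the third coordinate. From (\ref{Phi}), the residues at $q_\pm$ are $-Rr_\pm$. The first three coordinates of $\Phi_E(p_+)$ and of $\Phi_E(p_-)$ are both $(-8,-16i,8\sqrt3)$, which has two consequences.
\begin{itemize}
\item The first three coordinates of $r_++r_-$ vanish, so $R$ fixes $r_++r_-$.
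\item The reflection $N$ in the hyperplane normal to $(\frac{\sqrt3}{2},0,\frac12,0,0)$ fixes both $r_+$ and $r_-$.
\end{itemize}
The mirrors of $R$ and $N$ meet at the angle $\pi/3$, and so $(RN)^3=1$.

Let $G_1=1,G_2,\dots,G_{m+1}$ be elements of $O(5)$ with $G_{j+1}\in\{G_jR,\,G_jRN\}$. Take copies $E_1,\dots,E_m$ of $E$, and put the form $G_j\alpha$ on $E_j$. Its residues are $G_jr_\pm$ at $p_\pm$ and $-G_{j+1}r_\pm$ at $q_\pm$. For $j<m$, identify $q_\pm\in E_j$ with $p_\pm\in E_{j+1}$. The residues are opposite at every node, and consecutive blocks are doubly linked.

\emph{Odd genus.} Let $g=2m+1$ with $m\geq2$. Since $m$ is a sum of $2$'s and $3$'s, and $R^2=(RN)^3=1$, we can arrange that $G_{m+1}=1$. Close the chain by identifying $q_\pm\in E_m$ with $p_\pm\in E_1$. The resulting curve $C_0$ has $m$ components of genus $1$ and $2m$ nodes, so its arithmetic genus is $2m+1$.

\emph{Even genus.} Let $g=2m+2$ with $m\geq1$, and take $G_j=R^{j-1}$. On $\mathbb{P}^1$, the form
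$$\gamma=r_+\frac{d\zeta}{\zeta}+r_-\frac{d\zeta}{\zeta-1}$$
is a null tuple for the degree $1$ bundle $K(0+1+\infty)$. Attach a sphere carrying $-\gamma$ to $p_+,p_-\in E_1$, and a sphere carrying $R^m\gamma$ to $q_+,q_-\in E_m$, each at its points $0,1$. The residues at the two points $\infty$ are $r_++r_-$ and $-R^m(r_++r_-)=-(r_++r_-)$, and we identify these points as well. The resulting curve $C_0$ has $m$ components of genus $1$, two rational components, and $2m+3$ nodes. Its arithmetic genus is $2m+2$.

\emph{Smoothing.} In both cases, the forms define a nowhere zero $\Phi\in H^0(C_0,K)^5$ with $\Phi\cdot\Phi=0$. The pair $(C_0,\Phi)$ is admissible by Remark \ref{check}. We claim that the map
$$H^0(C_0,K)^5\to H^0(C_0,K^2),\qquad\Psi\mapsto\Phi\cdot\Psi,$$
is onto. Suppose that $\xi$ annihilates its image. Then the first term of $I_{\Phi_v}$ vanishes on both $\xi_v$ and $i\xi_v$, so $I_{\Phi_v}(i\xi_v)=-I_{\Phi_v}(\xi_v)$. Positivity forces $\xi_v=0$ for every $v$, and then $\xi=0$ by Lemma \ref{rigid}.

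Now take any smoothing $C_t$. The spaces $H^0(C_t,K)$ and $H^0(C_t,K^2)$ form holomorphic vector bundles. By the claim and the implicit function theorem, $\Phi$ extends to a holomorphic family $\Phi_t\in H^0(C_t,K)^5$ with $\Phi_t\cdot\Phi_t=0$. For small $t\neq0$, $\Phi_t$ is positive by Proposition \ref{gluing}. It is not isotropic, since its limit on $E_1$ is not.
\end{proof}

\subsection{Proof of existence in Euclidean space}

\begin{prop}\label{realize}
Let $\Phi$ be a positive and non-isotropic null $n$-tuple on a closed Riemann surface $M$ of genus $g$. Let $p_0\in M$ and $\Sigma=M\setminus\{p_0\}$.
\begin{enumerate}
\item There is a proper minimal map $X:\Sigma\to\R^n$ with Gauss map $[\Phi]$ and finite total curvature.
\item If $[\Phi]$ is injective and the span of $\Phi$ is not real, then there is a meromorphic function $f$ on $M$, with its only pole at $p_0$, such that $(X,f):\Sigma\to\R^{n+2}$ is a proper embedding.
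\end{enumerate}
Both maps are complete, stable, and not holomorphic.
\end{prop}

\begin{proof}
For $\eta\in H^0(K\otimes L^{-1}(kp_0))$, the exactness of $\eta\Phi$ on $\Sigma$ amounts to $2gn$ linear conditions. By Riemann-Roch, there is a solution $\eta\neq0$ once $k$ is large. Write $\eta\Phi=dF$ and put $X=2\re F$, so that $\partial X=\eta\Phi$. The map $F$ is meromorphic on $M$ and non-constant, so it has a pole at $p_0$. The leading coefficient there is a non-zero null vector. Hence $|X|\to\infty$ at $p_0$, which proves (1). The same reasoning, applied to the first non-constant Taylor coefficient of $F$ at a point of $\Sigma$, shows that $X$ has discrete fibres.

For (2), consider the real analytic set
$$\Delta=\{(p,q)\in\Sigma\times\Sigma: p\neq q,\ X(p)=X(q)\}.$$
It is a countable union of submanifolds, and we claim that they all have dimension at most $1$. Only countably many points of $\Delta$ involve a branch point. Away from these, both projections to $\Sigma$ restrict to immersions on any submanifold contained in $\Delta$. So a submanifold of dimension at least $2$ would contain the graph of a diffeomorphism $\iota$ between two disjoint disks, with $X\circ\iota=X$. Comparing tangent planes, $[\Phi\circ\iota]$ equals $[\Phi]$ or $[\overline\Phi]$, according to the orientation of $\iota$. The first case contradicts injectivity. The values of $\Phi$ on any disk have the same span as on $M$, so the second case would make the span real. This proves the claim.

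The line bundle $\mathcal{O}((2g+1)p_0)$ is very ample. In its space of sections, each of the conditions $f(p)=f(q)$, for $p\neq q$ in $\Sigma$, and $df(p)=0$ therefore has real codimension $2$. By the claim and Sard's theorem, almost every $f$ separates all pairs in $\Delta$ and has $df\neq0$ at the finitely many branch points of $X$. For such a non-constant $f$, the map $(X,f)$ is a proper injective immersion.

Proper maps are complete. Stability follows from Corollary \ref{stable} and Lemma \ref{pair}. Neither map is holomorphic, because $X_z(p)\cdot X_z(q)$ is not identically zero and adding $f$ does not change it.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{realize} to the null tuples of Proposition \ref{allgenera}.
\end{proof}

\section{Other conformal types and flat tori}

\subsection{Prescribing the Riemann surface}
With enough opposite pairs, the surplus in Lemma \ref{pair} controls every variation, and we need no information about $S_\Phi$. This is the regime of surfaces close to a holomorphic curve, where the examples of \cite{AM} and \cite{AMP} are found.

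\begin{proof}[Proof of Theorem A']
A line bundle of degree $2g$ on $M$ is base point free, so it has two independent sections $a,b$ with no common zero. Let $L$ be its square. Then
$$\Phi_0=(a^2-b^2,\ i(a^2+b^2),\ 2ab)$$
is a null tuple. It is not isotropic, as $\Phi_0(p)\cdot\Phi_0(q)=-2(a(p)b(q)-a(q)b(p))^2$.

The multiplication map $H^0(K)\otimes H^0(L)\to H^0(K\otimes L)$ is onto. For $g=1$ this is clear. For $g\geq2$, two abelian differentials with no common zero give an exact sequence
$$0\to K^{-1}\otimes L\to L\oplus L\to K\otimes L\to0,$$
and $H^1(K^{-1}\otimes L)=0$ because this bundle has degree $2g+2$.

Let $\psi_1,\dots,\psi_{3g+1}$ be a basis of $H^0(L)$. For $c>0$, put
$$\Phi=(\Phi_0,\ c\psi_1,\ -ic\psi_1,\ \dots,\ c\psi_{3g+1},\ -ic\psi_{3g+1}).$$
By Lemma \ref{pair} and the surjectivity above, $I_\Phi-I_{\Phi_0}$ is $c^2$ times a fixed positive definite form. So for large $c$, $\Phi$ is a positive and non-isotropic null $(6g+5)$-tuple. The map $[\Phi]$ is injective because $L$ is very ample. The span of $\Phi$ lies in $\{z_5=-iz_4\}$ but not in $\{z_5=iz_4\}$, so it is not real. Proposition \ref{realize} completes the proof.
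\end{proof}

\subsection{Flat tori}
For a point $M$ of the Teichm\"uller space $\mathcal{T}_g$ and a class $\rho\in H^1(M,\R^n)$, let $\mathbf{E}(M,\rho)$ be the least energy of a closed $\R^n$-valued $1$-form representing $\rho$. The minimum is attained by the harmonic representative, which we write as $2\re\Phi$ with $\Phi\in H^0(K)^n$. Both $\Phi$ and $\mathbf{E}$ are determined by $\rho$, the normalized differentials and the period matrix, and they depend smoothly on $(M,\rho)$.

\begin{lem}\label{hessian}
$M$ is a critical point of $\mathbf{E}(\cdot,\rho)$ if and only if $\Phi\cdot\Phi=0$. If so, and if $\Phi$ has no zeros, then the Hessian on $T_M\mathcal{T}_g=H^0(K^2)^*$ is $8I_\Phi$.
\end{lem}

\begin{proof}
Let $\mu$ be a smooth Beltrami form, with associated functional $\xi$, and let $M_t$ be the conformal structure given by $t\mu$. By (\ref{RS}) and the minimizing property of harmonic forms, the derivative of $\mathbf{E}(M_t,\rho)$ at $t=0$ is $-4\re\xi(\Phi\cdot\Phi)$. This gives the first statement.

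Suppose now that $\Phi$ is a null tuple. For $t\neq0$, every representative of $\rho$ can be written as $2\re\Phi+t\,dV$. By (\ref{RS}), its energy on $M_t$ is
$$\mathbf{E}(M,\rho)+2t^2\mathcal{R}(\mu\Phi,V)+O(|t|^3)(1+\|V_z\|^2),$$
with a constant independent of $V$. Since $\mathcal{R}(\mu\Phi,V)\geq\frac12\|V_z\|^2-C$, the minimum over $V$ is attained in a set where $\|V_z\|$ is bounded independently of small $t$. Proposition \ref{formula} then gives
$$\mathbf{E}(M_t,\rho)=\mathbf{E}(M,\rho)+4t^2I_\Phi(\xi)+O(|t|^3).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $M$ and $\Phi$ from Proposition \ref{canonical}. Append $n-5$ zero components to $\Phi$, which does not change $I_\Phi$, and let $\rho$ be the class of $2\re\Phi$. By Lemma \ref{hessian}, $M$ is a critical point of $\mathbf{E}(\cdot,\rho)$ with positive definite Hessian.

By the implicit function theorem, for every $\rho'$ near $\rho$, the function $\mathbf{E}(\cdot,\rho')$ has a critical point $M'$ near $M$, again with positive definite Hessian. The corresponding $\Phi'$ is close to $\Phi$, so it has no zeros and is not isotropic. By Lemma \ref{hessian} once more, it is a positive null tuple.

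Since $n\leq2g$, we can choose $\rho'$ so that its $n\times2g$ matrix of periods is rational and has rank $n$. The periods then generate a lattice $\Gamma\subset\R^n$, and
$$X=2\re\int\Phi':M'\to\R^n/\Gamma$$
is a conformal minimal immersion. It is full because its periods span $\R^n$, it is stable by Corollary \ref{stable}, and it is not holomorphic because $\Phi'$ is not isotropic.
\end{proof}

\end{document}
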